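\documentclass[a4paper,11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title{Mathematical theory for uniqueness and narrow-gap trapped modes
in the linear water-wave problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This work settles the uniqueness question for two-dimensional time-harmonic
water waves in the presence of one fixed body. We prove that there is no
trapped mode at any frequency. The body may be surface-piercing or submerged
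and may have any shape. The water may be infinitely deep, or bounded by an
arbitrary bottom that is horizontal at infinity. The proof combines the decay
of the evanescent modes with a conformal multiplier whose sign does not depend
on the geometry. The same mechanism shows that all eigenvalues of the
two-dimensional sloshing problem are simple. We also prove that the restriction
to one body is sharp in a strong sense: any finite set of frequencies can be
trapped by two submerged bodies, or in three dimensions by one submerged ring.
These modes are resonances of a narrow gap between the body and the free
surface. They are obtained by reducing the problem to characteristic equations
for the dominant mode of the gap.
\end{abstract}

\section{Introduction}

The linear theory of surface waves is the standard model for the interaction of
the sea with ships, breakwaters and bottom topography. Its most basic question
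is whether the incident wave determines the motion of the fluid. Uniqueness
fails exactly when the structure supports a \emph{trapped mode}, that is, a free
oscillation of finite energy. The frequency of such a mode is an eigenvalue
embedded in the continuous spectrum. The question goes back to Kreisel
\cite{Kr}, John \cite{Jo} and Ursell \cite{Ur50}, and it appears in Ursell's
list of unsolved problems \cite{Ur92}. We refer to \cite{KMV,LM} for surveys.

Many sufficient conditions for uniqueness have been found. John \cite{Jo}
treated a surface-piercing body that lies between the vertical lines through its
waterline. Simon and Ursell \cite{SU} replaced these by inclined lines, at
$45^\circ$ in deep water. Submerged bodies were treated by Ursell \cite{Ur50}
for the circle and by Maz'ya \cite{Ma} under a condition of star-shaped type;
see also \cite{We}. Conditions on an uneven bottom were given in \cite{Kr,VM},
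and uniqueness in restricted frequency ranges was obtained in \cite{Mc99,Ku}.
In the opposite direction, M.~McIver \cite{Mc96} constructed a trapped mode for
\emph{two} surface-piercing bodies, whose contours are streamlines of an
explicit potential at one frequency. This procedure was extended to floating
rings in \cite{MM} and to pairs of submerged bodies in \cite{Mc00}. Numerical
evidence of trapping by submerged obstacles was reported in \cite{EP,Po,MP}.

Each of the uniqueness theorems above restricts the shape or the frequency. To
the best of our knowledge, it has remained open in two dimensions whether
uniqueness holds for one body of general shape, and even for a general bottom
with no body at all. In this paper we answer both questions. Let
$W\subset\{(x,y):y<0\}$ be the fluid domain, $F\subset\{y=0\}$ the free surface,
and $S$ the rigid boundary, which consists of the bottom and the wetted
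contours of the bodies. Let $\nu>0$ be the square of the angular frequency
divided by the acceleration of gravity; we call $\nu$ the frequency for short.
A trapped mode is a nonzero single-valued solution of
\begin{align}
 \Delta\phi&=0 &&\text{in } W,\label{eq:1}\\
 \partial_y\phi&=\nu\phi &&\text{on } F,\label{eq:2}\\
 \partial_n\phi&=0 &&\text{on } S,\label{eq:3}
\end{align}
such that
\begin{equation}\label{eq:4}
 \int_W|\nabla\phi|^2\,dx\,dy+\int_F|\phi|^2\,dx<\infty .
\end{equation}
By Green's formula, a solution of \eqref{eq:1}--\eqref{eq:3} that obeys the
outgoing radiation condition carries no wave to infinity and satisfies
\eqref{eq:4} (cf.\ \cite{KMV}). Thus the scattering and radiation problems have
at most one solution if and only if there is no trapped mode. Our main
contributions are the following.
\begin{itemize}
\item[(i)] If there is at most one body, then \eqref{eq:1}--\eqref{eq:4} has
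only the zero solution for every $\nu>0$. No condition is placed on the shape
of the body, on its angles with the free surface, or on the shape of the bottom
in a bounded region. This is Theorem~\ref{thm:unique}. As a by-product,
Theorem~\ref{thm:slosh} shows that all sloshing eigenvalues of a simply
connected planar container are simple. This was proved for the fundamental
eigenvalue in \cite{KKM}, and the general case is listed as open in \cite{GP}.

\item[(ii)] For any frequencies $\nu_1<\dots<\nu_N$, there are two submerged
bodies that support a trapped mode at every $\nu_j$. In three dimensions a
single submerged ring does the same. This is Theorem~\ref{thm:trap}. We know of
no earlier structure in open water with arbitrarily many prescribed trapping
frequencies.
\end{itemize}

Our starting point is the method of Lin, Lu and Zhang \cite{LLZ} for
electromagnetic resonances in a narrow annular gap. They separate the dominant
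waveguide mode from the remaining modes, control the remainder uniformly, and
arrive at a scalar characteristic equation. We apply this reduction to the thin
layer of water above a body. In \cite{LLZ} the resonances have a small nonzero
imaginary part. In our setting symmetry leaves only one radiating mode, so one
more scalar equation makes the imaginary part vanish exactly, and this gives
(ii). Thin layers above a body were used by Nazarov \cite{Na08} to create
eigenvalues below a cut-off, and the tuning of finitely many parameters to
retain an embedded eigenvalue is in the spirit of \cite{Na13}.

The main difficulty in (i) is to find an integral identity that has a sign for
every geometry. Multiplier identities and conformal maps are classical tools in
this subject \cite{Kr,VM,Ma,We,KMV}. Three observations allow us to use them
without geometric assumptions. First, since the fluid lies below a straight
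line, its Riemann map is a Pick function, which yields a universal monotonicity
along the free surface. Second, once the dominant mode is removed, the remaining
modes decay just fast enough for the resulting multiplier. Third, the one pole
of the multiplier that has the wrong sign can be placed at a stagnation point of
the flow.

The paper is arranged as follows. Section~2 fixes the geometry and recalls some
function theory. Section~3 describes the field far from the bodies. Uniqueness
is proved in Section~4, and the narrow-gap modes are constructed in Section~5.
Section~6 contains some discussion. Two technical lemmas are proved in the
appendices.

\section{Preliminaries}

\subsection{Geometry and notations}

We write $z=x+iy$ and $\C_-=\{\Im z<0\}$. All curves are Lipschitz. We consider
two kinds of sea.
\begin{itemize}
\item[(1)] \emph{Deep water}: there is no bottom.
\item[(2)] \emph{Finite depth}: the bottom is a simple curve in $\C_-$, not
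necessarily a graph. For some $L>0$ it consists of the half-lines
$\{\pm x\ge L,\ y=-H_\pm\}$ and an arc that joins them in $|x|<L$.
\end{itemize}
Bodies are disjoint from each other and from the bottom. They are also of two
kinds.
\begin{itemize}
\item[(1)] A \emph{submerged body} is a closed Jordan region in $\C_-$, or a
simple arc in $\C_-$ (a plate).
\item[(2)] A \emph{surface-piercing body} is the closed region between a segment
$[a,b]\subset\R$ and a simple arc that joins $a$ to $b$ through $\C_-$. It may
also be a simple arc that lies in $\C_-$ except for one endpoint $a=b\in\R$
(a barrier).
\end{itemize}
The domain $W$ is the part of $\C_-$ above the bottom and outside the bodies,
and $F$ is $\R$ with the segments $[a,b]$ removed. We take $L$ so large that the
bodies lie in $|z|<L$. Condition \eqref{eq:3} is understood weakly:
$\int_W\nabla\phi\cdot\nabla v=0$ for every $v\in H^1(W)$ whose support is
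bounded and has positive distance from $\R$. Since the problem has real
coefficients, we may and shall assume that $\phi$ is real.

\subsection{The complex potential and conformal charts}

The flux of $\nabla\phi$ around a submerged body is zero. Hence $\phi$ has a
single-valued harmonic conjugate $\psi$, and $f=\phi+i\psi$ is holomorphic in
$W$. Condition \eqref{eq:2} reads
\begin{equation}\label{eq:lc}
 \Im(f'+i\nu f)=0\quad\text{on }F,
\end{equation}
so $f$ continues analytically across $F$. We use three standard facts.
\begin{itemize}
\item[(C1)] A conformal map from a half-plane or an annulus onto a domain with
locally connected boundary extends continuously to the boundary, in the
spherical metric. Its inverse extends conformally across straight boundary
segments \cite{Pom}.

\item[(C2)] The Dirichlet integral is conformally invariant, and so is the weak
form of \eqref{eq:3}. In a chart as in (C1), $f$ therefore extends by reflection
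across every open boundary arc that corresponds to $S$, and $\psi$ is constant
on that arc.

\item[(C3)] Let $z:\C_-\to\C_-$ be holomorphic, and suppose that it extends
analytically, with real values, across an open set $I\subset\R$. By the
Nevanlinna representation of Pick functions \cite{Do}, there are $A\ge0$ and a
positive measure $\mu$ on $\R\setminus I$ such that
\begin{equation}\label{eq:pick}
 z'(s)=A+\int_{\R\setminus I}\frac{d\mu(\tau)}{(s-\tau)^2},\qquad s\in I .
\end{equation}
\end{itemize}

\section{The field far from the bodies}

In this section we determine the rate of decay of a trapped mode. These rates
decide which multipliers can be used in Section~4.

\subsection{Mode expansion in water of finite depth}

For a depth $H$, define $k>0$ and $\kappa_n$, $n\ge1$, by
\begin{equation}\label{eq:disp}
 k\tanh kH=\nu,\qquad \kappa_n\tan\kappa_nH=-\nu,\qquad
 (n-\tfrac12)\pi<\kappa_nH<n\pi .
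\end{equation}
Let $Y_0$ and $Y_n$ be the functions $\cosh k(y+H)$ and $\cos\kappa_n(y+H)$,
normalized in $L^2(-H,0)$. They are the eigenfunctions of a Sturm--Liouville
problem and form an orthonormal basis. Only $Y_0$ gives a propagating mode. We
normalize $\psi$ so that $\psi=0$ on the bottom.

\begin{lemma}\label{lem:finite}
Let $\phi$ satisfy \eqref{eq:1}--\eqref{eq:4} in water of finite depth. There is
$\beta>1/2$ such that
\[
 |f(z)|+|f'(z)|\le Ce^{-\beta\pi|x|/H_\pm}\qquad\text{for }\pm x\ge L+1 .
\]
\end{lemma}
\begin{proof}
Expand $\phi(x,\cdot)$ in the basis $\{Y_n\}$ for $x>L$, with $H=H_+$. The
coefficient of $Y_0$ is a combination of $e^{\pm ikx}$, and that of $Y_n$ is a
combination of $e^{\pm\kappa_nx}$. By \eqref{eq:4} only the decaying terms
remain. Hence $f=\sum_{n\ge1}a_ne^{-\kappa_n(z+iH)}$ with real $a_n$. The claim
follows because $\kappa_1H>\pi/2$. The side $x<-L$ is treated in the same way.
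\end{proof}

\subsection{Expansion in deep water}

\begin{lemma}\label{lem:deep}
Let $\phi$ satisfy \eqref{eq:1}--\eqref{eq:4} in deep water. For a suitable
choice of the constant in $\psi$, there is $\alpha_0\in\R$ such that
\[
 f(z)=\frac{i\alpha_0}{z}+\cO(|z|^{-2}),\qquad
 f'(z)=-\frac{i\alpha_0}{z^2}+\cO(|z|^{-3})
 \qquad\text{as }z\to\infty\text{ in }\overline{\C_-}.
\]
\end{lemma}
\begin{proof}
By \eqref{eq:lc}, $h=f'+i\nu f$ extends by reflection to $|z|>L$, and its
Laurent coefficients are real. By \eqref{eq:4} and Poincar\'e's inequality, the
$L^2$ norm of $\Im h=\nu\phi-\partial_y\phi$ over $\{L<|z|<R\}$ grows at most
polynomially in $R$. So $h$ has at most a pole at infinity. On the negative
imaginary axis the mean value inequality gives $|f'|\le C/|z|$, hence
$h=\cO(\log|z|)$ there. Thus there is no pole. After adding a constant to $\psi$
we have $h=h_1/z+\cO(|z|^{-2})$ with $h_1\in\R$.

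In the region $\{\pm x\ge0,\ y\le0,\ |z|>2L\}$ put
\[
 f_\pm(z)=-\int_{\ell_\pm}e^{i\nu t}h(z+t)\,dt ,
\]
where $\ell_\pm$ is the ray from $0$ in the direction $\pm1+i$. On this ray
$|z+t|\ge|z|/\sqrt2$, and $e^{i\nu t}$ decays exponentially. Integration by parts
gives $f_\pm'+i\nu f_\pm=h$, and shows that $f_\pm$ has the stated expansions
with $\alpha_0=-h_1/\nu$. Finally $f-f_\pm=c_\pm e^{-i\nu z}$, and $c_\pm=0$
because $\phi\in L^2(F)$.
\end{proof}

\section{Uniqueness for one body over an arbitrary bottom}

In Sections 4.1--4.3 we suppose that there is at most one body and that $\phi$
is a trapped mode. We reach a contradiction in three steps.
\begin{enumerate}
\item[(1)] We cut the fluid along a streamline, if necessary, so that there is
exactly one body and it pierces the surface.
\item[(2)] We map the fluid onto a half-plane and construct the multiplier.
\item[(3)] We apply Cauchy's theorem and check that all terms have the same
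sign.
\end{enumerate}

\subsection{Reduction to a surface-piercing body}

\begin{lemma}\label{lem:cut}
Suppose that the body is submerged, and let $c$ be the value of $\psi$ on it.
Then $\{\psi=c\}$ contains a simple arc that joins the body through $W$ to a
point of $F$.
\end{lemma}
\begin{proof}
Map $W$ conformally onto an annulus, with the body corresponding to the inner
circle. The outer circle consists of an open arc, which we still call $F$, and a
closed arc $B$. The arc $B$ corresponds to the bottom together with its two
ends; in deep water it is a single point. By (C2) and Lemmas~\ref{lem:finite}
and \ref{lem:deep}, $\psi$ is continuous on the closed annulus and vanishes on
$B$. Moreover, $f$ is nonconstant and analytic across $F$ and the inner circle.

Away from $B$, the set $\{\psi=c\}$ is therefore a locally finite union of
analytic arcs that meet only at zeros of $f'$. Along each arc $\phi$ is strictly
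monotone. Around each zero, arcs on which $\phi$ increases alternate with arcs
on which it decreases.

Take a point of the inner circle where the restriction of $\phi$ to that circle
is maximal. Choose a local conformal coordinate $t$ in which the circle is real
and the annulus lies in $\Im t>0$. Then $f=f(0)-a\,t^{2j}+\cdots$ with $a>0$ and
$j\ge1$. Hence a level arc enters the annulus in the direction
$\arg t=\pi/(2j)$, and $\phi$ increases along it. Continue it through every
interior zero of $f'$ along an arc on which $\phi$ increases. This gives a
simple path $\Gamma_+$. It cannot approach the inner circle again, since $\phi$
exceeds its maximum there. By the local structure of the level set, $\Gamma_+$
either ends at a point of $F$, or leaves every compact set disjoint from $B$.
Starting from a minimum of $\phi$ on the inner circle, we obtain in the same way
a path $\Gamma_-$ on which $\phi$ decreases. The two paths are disjoint.

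Suppose that neither path ends on $F$. Then both tend to $B$, and $c=0$. The
two paths divide the annulus into two components, and a connected one-sided
neighborhood of $F$ lies in one of them. On the boundary of the other component
$\psi=0$. By the maximum principle $\psi$ vanishes in that component, so $f$ is
constant. This is a contradiction.
\end{proof}

We now define a simply connected domain $\Omega\subset W$.
\begin{itemize}
\item If the body pierces the surface, let $\Omega=W$.
\item If it is submerged, remove from $W$ the arc of Lemma~\ref{lem:cut}.
\item If there is no body, choose a point of $F$ where $\phi\ne0$. Such a point
exists by \eqref{eq:2} and uniqueness for the Cauchy problem. There
$\partial_x\psi=-\nu\phi\neq0$, so a level arc of $\psi$ leaves $F$
transversally. Remove a short piece of this arc from $W$.
\end{itemize}
In all cases $\partial\Omega$ is locally connected. It consists, in this order,
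of a half-line $F_-=(-\infty,a)$, a part on which $\psi$ is constant, a
half-line $F_+=(b,\infty)$ with $b\ge a$, and the bottom if there is one. We
call the second part the \emph{hull}.

\subsection{The conformal chart and the multiplier}

\begin{lemma}\label{lem:chart}
There are a conformal map $z(s)$ of $\C_-$ onto $\Omega$ and numbers
$1<K_\pm\le\infty$ such that the following hold for
\[
 \Phi=f\circ z,\qquad u=\Re\Phi,\qquad I_-=(-K_-,-1),\qquad I_+=(1,K_+).
\]
\begin{itemize}
\item[(i)] The functions $z$ and $\Phi$ extend analytically across $I_\pm$, and
$z$ maps $I_\pm$ onto $F_\pm$ with $z'>0$. On $I_\pm$,
\begin{equation}\label{eq:imsq}
 \Im\big(\Phi'^2\big)=-\nu z'\,(u^2)' .
\end{equation}
\item[(ii)] The function $\Phi$ extends analytically across $(-1,1)$ and
$\R\setminus[-K_-,K_+]$, and $\Phi'$ is real there. Also
$\Phi'\in L^2(\C_-)$.
\item[(iii)] In finite depth, $K_\pm<\infty$ and $\Phi'=\cO(|s|^{-3})$ at
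infinity. As $r=|s\mp K_\pm|\to0$,
\[
 z'=\cO(r^{-1}),\qquad u=\cO(r^{\beta}),\qquad \Phi'=\cO(r^{\beta-1}).
\]
\item[(iv)] In deep water, $K_\pm=\infty$, and for some $\alpha\in\R$ we have,
at infinity,
\[
 z'=\cO(1),\qquad \Phi=i\alpha s^{-1}+\cO(|s|^{-2}),\qquad
 \Phi'=-i\alpha s^{-2}+\cO(|s|^{-3}).
\]
\end{itemize}
\end{lemma}
\begin{proof}
Start with any conformal map of $\C_-$ onto $\Omega$. By (C1), the sets $F_-$,
the hull, $F_+$ and the bottom correspond to consecutive nondegenerate arcs of
$\R\cup\{\infty\}$. In deep water the last arc is replaced by the point that
corresponds to $z=\infty$. Since $\psi$ is constant on the hull and on the
bottom, $\Phi$ extends by reflection across these two open arcs.

In finite depth, $u$ tends to zero at both ends of the bottom arc by
Lemma~\ref{lem:finite}. So $u$ has an extremum at an interior point $s_*$ of
that arc. Since $\psi$ is constant on the arc, $s_*$ is a critical point of
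$\Phi$. In deep water let $s_*$ be the point that corresponds to $z=\infty$. We
compose with an automorphism of $\C_-$ so that the hull corresponds to $[-1,1]$
and $s_*=\infty$.

On $I_\pm$, condition \eqref{eq:2} gives $\Phi'=u'-i\nu z'u$, which implies
\eqref{eq:imsq}. Together with \eqref{eq:4}, this proves (i) and (ii).

In finite depth, $\Phi$ is analytic at $s=\infty$ and has a critical point
there. So $\Phi=\Phi(\infty)+\cO(|s|^{-2})$ and $\Phi'=\cO(|s|^{-3})$. The
variable $\omega=e^{-\pi z/H_+}$ maps the half-strip $\Omega\cap\{x>L'\}$, with
$L'$ large, onto a half-disc. By reflection in its diameter, $s$ is a conformal
function of $\omega$ near $\omega=0$. Hence $|\omega|$ is comparable to
$|s-K_+|$, and $z'=\cO(|\omega|^{-1})$. Lemma~\ref{lem:finite} states that
$|f|+|f'|=\cO(|\omega|^\beta)$. The other end is similar, and (iii) follows.

In deep water, reflection near infinity gives $z=As+\cO(1)$ and
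$z'=A+\cO(|s|^{-2})$ with $A>0$. So (iv) follows from Lemma~\ref{lem:deep}.
\end{proof}

We define the multiplier $m$ and the function $Z$ by
\begin{equation}\label{eq:m}
 m(s)=\frac{(s^2-1)^2}{s},\qquad Z(s)=m(s)\,z'(s).
\end{equation}
The next lemma replaces the geometric hypotheses of the earlier uniqueness
theorems.

\begin{lemma}\label{lem:mono}
We have $\pm Z>0$ and $Z'>0$ on $I_\pm$.
\end{lemma}
\begin{proof}
Since $\Omega\subset\C_-$, formula \eqref{eq:pick} applies with $I=I_+$. It
gives
\[
 Z(s)=\frac{(s+1)^2}{s}\left[A(s-1)^2+\int_{\R\setminus I_+}
 \Big(\frac{s-1}{s-\tau}\Big)^2d\mu(\tau)\right],\qquad s\in I_+ .
\]
If $\tau\le1$, then $(s-1)/(s-\tau)$ is positive and nondecreasing on $I_+$. If
$\tau\ge K_+$, the same is true of $(s-1)/(\tau-s)$. Thus the bracket, which
equals $(s-1)^2z'(s)>0$, is nondecreasing. The factor $(s+1)^2/s$ is positive
and has derivative $1-s^{-2}>0$. This proves the claim on $I_+$. For $I_-$,
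apply the same argument to $-\overline{z(-\bar s)}$ and use that $m$ is odd.
\end{proof}

\subsection{The uniqueness theorem}

We can now prove the first main result.

\begin{theorem}\label{thm:unique}
Let the water be deep or of finite depth, and let it contain at most one body,
either submerged or surface-piercing, as described in Section~2.1. Then for
every $\nu>0$ the problem \eqref{eq:1}--\eqref{eq:4} has only the zero solution.
\end{theorem}
\begin{proof}
Suppose that $\phi\ne0$, and take the chart of Lemma~\ref{lem:chart}. Remove
from $\C_-\cap\{|s|<1/r\}$ the discs of a small radius $r$ about $0$ and $\pm1$.
In finite depth, remove also those about $K_+$ and $-K_-$. The function
$m\Phi'^2$ is holomorphic on the closure of the remaining region. Therefore
\begin{equation}\label{eq:cauchy}
 \Im\oint m(s)\Phi'(s)^2\,ds=0,
\end{equation}
where the real axis is traversed from left to right. Since $\Phi'\in L^2(\C_-)$,
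we may let $r\to0$ along a sequence for which
\[
 r\int_{\C_-\cap\{|s\mp1|=r\}}|\Phi'|^2\,|ds|\to0
\]
for both signs. We list the contributions to \eqref{eq:cauchy}.

\medskip\noindent
(1) \emph{The hull and the bottom.} On these parts of the real axis $m\Phi'^2$
is real, so they contribute zero.

\medskip\noindent
(2) \emph{The semicircles about $\pm1$.} Here $|m|\le Cr^2$, so the contribution
is $o(1)$.

\medskip\noindent
(3) \emph{The semicircle about $0$.} It runs counterclockwise from $-r$ through
$-ir$ to $r$. The residue of $m$ is $1$ and $\Phi'(0)$ is real. The contribution
is $\pi\Phi'(0)^2+o(1)$.

\medskip\noindent
(4) \emph{The semicircles about $\pm K_\pm$.} They contribute
$\cO(r^{2\beta-1})=o(1)$, because $\beta>1/2$.

\medskip\noindent
(5) \emph{The large semicircle.} It runs clockwise. In deep water
$m\Phi'^2=-\alpha^2/s+\cO(|s|^{-2})$, so the contribution is
$\pi\alpha^2+o(1)$. In finite depth $m\Phi'^2=\cO(|s|^{-3})$, and the same
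formula holds with $\alpha=0$.

\medskip\noindent
(6) \emph{The free surface.} Let $I_\pm^r$ be the part of $I_\pm$ on the
contour. By \eqref{eq:imsq}, the contribution is
\[
 -\nu\int_{I_-^r\cup I_+^r}Z\,(u^2)'\,ds
 =\nu\int_{I_-^r\cup I_+^r}Z'u^2\,ds
 +\nu(Zu^2)(1+r)-\nu(Zu^2)(-1-r)+e_r ,
\]
where $e_r$ comes from the two outer endpoints. The two terms at the inner
endpoints are nonnegative by Lemma~\ref{lem:mono}. In finite depth
$e_r=\cO(r^{2\beta-1})$. In deep water $Z=\cO(|s|^3)$, and $u=\cO(s^{-2})$ on
the real axis because $i\alpha/s$ is purely imaginary there. So $e_r=\cO(r)$.

\medskip
Adding the contributions and using monotone convergence, we obtain
\[
 \nu\int_{I_-\cup I_+}Z'u^2\,ds+\pi\Phi'(0)^2+\pi\alpha^2\le0 .
\]
Since $Z'>0$, it follows that $\phi=0$ on $F_+$. By \eqref{eq:2} also
$\partial_y\phi=0$ there. Hence $\phi=0$ in $W$, which is a contradiction.
\end{proof}

\begin{remark}
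At the waterline the proof uses only that the energy is finite, so no condition
on the contact angles is needed. The theorem also shows that a resonance
computed for a single fixed two-dimensional body, however sharp, is never
exactly trapped.
\end{remark}

\subsection{Simplicity of the sloshing eigenvalues}

Formula \eqref{eq:pick} is equally effective in a bounded container. We show
that an eigenfunction cannot vanish at an end of the free surface. A similar use
of monotone coefficients for the fractional Laplacian appears in \cite{FLS}.

\begin{theorem}\label{thm:slosh}
Let $W\subset\C_-$ be a bounded, simply connected Lipschitz domain with
$\partial W\cap\R=[a,b]$, $a<b$. Put $F=(a,b)$ and
$S=\partial W\setminus[a,b]$. Then every eigenvalue $\nu$ of
\eqref{eq:1}--\eqref{eq:3} in $H^1(W)$ is simple.
\end{theorem}
\begin{proof}
For $\nu=0$ the eigenfunctions are the constants, so let $\nu>0$. Weak solutions
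of Robin problems with bounded coefficients on Lipschitz domains are continuous
up to the boundary \cite{Ni}. It therefore suffices to show that a real solution
with $\phi(a,0)=0$ vanishes identically.

Let $z$ map $\C_-$ conformally onto $W$, with $(0,\infty)$ corresponding to $F$
and $z(0)=a$. Put $u=\phi\circ z$, and $\rho=z'$ on $(0,\infty)$. Since $z$ is
bounded and nonconstant, \eqref{eq:pick} holds with $A=0$ and with $\mu\ne0$
supported in $(-\infty,0]$. Thus $\rho'<0$. The Riemann map of a Lipschitz domain
is H\"older continuous \cite{Pom}. So for some $\gamma\in(0,1/2]$,
\[
 s\rho(s)\le z(s)-a\le C\min(s^\gamma,1),\qquad s>0 .
\]
The Neumann datum of $u$ is $q=\nu\rho u$ on $(0,\infty)$ and zero on
$(-\infty,0)$. For $0<\theta<1$, scaling gives
\begin{equation}\label{eq:scal}
 \int_0^\infty\tau^{\theta-1}\big|\log|1-s/\tau|\big|\,d\tau
 \le C_\theta|s|^\theta,\qquad s\in\C .
\end{equation}
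We claim that
\begin{equation}\label{eq:log}
 u(s)=-\frac1\pi\int_0^\infty q(\tau)\log|1-s/\tau|\,d\tau .
\end{equation}
Indeed, the difference of the two sides extends by even reflection to a harmonic
function on $\C\setminus\{0\}$. By \eqref{eq:scal} with $\theta=\gamma$, it tends
to $0$ at the origin and is $\cO(|s|^\gamma)$ at infinity. So it vanishes.

Suppose that $|u(s)|\le Cs^{\theta}$ on $(0,\infty)$ for some
$\theta\in[0,3/4]$. Then $|q(\tau)|\le C\tau^{\theta'-1}$ with
$\theta'=\min(\theta+\gamma,3/4)$. By \eqref{eq:scal} and \eqref{eq:log},
$|u(s)|\le Cs^{\theta'}$. Starting from $\theta=0$, we reach
$|u(s)|\le C\min(s^{3/4},1)$ in finitely many steps.

It follows that $q\in L^2$, and that $\rho u^2\to0$ at $0$ and at $\infty$. By
\eqref{eq:log}, $u'$ is, up to sign, the Hilbert transform of $q$. This
transform is skew-symmetric on $L^2(\R)$, so
\[
 0=\int_0^\infty qu'\,ds=-\frac\nu2\int_0^\infty\rho'u^2\,ds .
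\]
Hence $\phi=0$ on $F$, and then $\phi=0$ in $W$.
\end{proof}

\section{Trapped modes generated by a narrow gap}

In this section we show that a second body, or a third dimension, changes the
picture completely. We fix a constant depth $H$ and frequencies
$0<\nu_1<\dots<\nu_N$. Two cases are treated together by means of a parameter
$\sigma\in\{0,1\}$.
\begin{itemize}
\item If $\sigma=0$, we seek two-dimensional modes that are even in $x$. A body
in $x>0$ stands for a pair of mirror images.
\item If $\sigma=1$, we seek axisymmetric modes in the layer
$\R^2\times(-H,0)$, and $x$ is the distance from the axis. A body in $x>0$
stands for a ring, and the gap above it is annular.
\end{itemize}
In both cases we work in $x>0$ with the measure $x^\sigma dx\,dy$.

\subsection{A mode matching formulation}

Let $J(t)=\cos t$ if $\sigma=0$, and let $J$ be the Bessel function $J_0$ if
$\sigma=1$. With $k$ as in \eqref{eq:disp}, the standing wave
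$\Psi=J(kx)Y_0(y)$ solves the problem without bodies. Let $k_j$ correspond to
$\nu_j$. Choose $x_0>0$ and $L>x_0+1$ such that
\begin{equation}\label{eq:choice}
 J(k_jx_0)\ne0,\qquad J'(k_jL)\ne0,\qquad j=1,\dots,N .
\end{equation}
Let $g\in C^1[0,1]$ with $0<g<M$, and let $0<\delta\ll1$. The body and the gap
are
\begin{align*}
 D_\delta&=\{(x_0+\delta t,y):\ 0\le t\le1,\ -M\delta^2\le y\le-\delta^2g(t)\},\\
 G_\delta&=\{(x_0+\delta t,y):\ 0<t<1,\ -\delta^2g(t)<y<0\}.
\end{align*}
Put $\Pi=(0,L)\times(-H,0)$ and $\Pi_\delta=\Pi\setminus D_\delta$. We equip the
real space $H^1(\Pi_\delta;x^\sigma dx\,dy)$ with the norm
\[
 \|v\|^2=\int_{\Pi_\delta}|\nabla v|^2x^\sigma dx\,dy
 +\int_0^Lv(x,0)^2x^\sigma dx .
\]

Fix $\nu=\nu_j$. In $x>L$ the evanescent modes are $E_n(x)Y_n(y)$, $n\ge1$.
Here $E_n(x)=e^{-\kappa_nx}$ if $\sigma=0$, and $E_n$ is the modified Bessel
function $K_0(\kappa_nx)$ if $\sigma=1$. The numbers $d_n=-E_n'(L)/E_n(L)$ are
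positive and comparable to $n$. Write $v_n=\int_{-H}^0v(L,y)Y_n(y)\,dy$, and
define the bounded symmetric form
\[
 Q(v,w)=\int_{\Pi_\delta}\nabla v\cdot\nabla w\,x^\sigma dx\,dy
 -\nu\int_0^L(vw)(x,0)\,x^\sigma dx+L^\sigma\sum_{n\ge1}d_nv_nw_n .
\]
Suppose that $\phi\ne0$ satisfies
\begin{equation}\label{eq:match}
 Q(\phi,v)=0\ \text{ for all }v,\qquad\text{and}\qquad \phi_0=0 .
\end{equation}
The first condition implies $(\partial_x\phi)_0=0$ and
$(\partial_x\phi)_n=-d_n\phi_n$ at $x=L$. Hence the Cauchy data of $\phi$ on
$x=L$ agree with those of $\sum_{n\ge1}\phi_nE_n(x)Y_n(y)/E_n(L)$. This series
extends $\phi$ to a trapped mode. It thus suffices to solve \eqref{eq:match}.

\subsection{The dominant mode and the characteristic equations}

The dominant mode in the gap is independent of $y$. As we shall see, its
amplitude is governed by the Sturm--Liouville problem
\begin{equation}\label{eq:string}
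 -(gU')'=\lambda U\ \text{ in }(0,1),\qquad U(0)=U(1)=0 .
\end{equation}
Let $\lambda_n(g)$, $n\ge1$, be its eigenvalues. Let $U_n(g)$ be the
eigenfunctions, normalized by $\int_0^1U_n^2=1$ and $U_n'(0)>0$.

\begin{lemma}\label{lem:string}
There are a positive $g_*\in C^1[0,1]$ and
$\chi_1,\dots,\chi_{2N}\in C_c^\infty(0,1)$ with the following property. If
$g_p=g_*+\sum_ip_i\chi_i$ for $p\in\R^{2N}$, then the map
\[
 \mathcal G(p)=\Big(\lambda_{2j}(g_p)-\nu_j,\ \int_0^1U_{2j}(g_p)\,dt\Big)_{j=1}^N
\]
satisfies $\mathcal G(0)=0$ and is a diffeomorphism near $p=0$.
\end{lemma}
\begin{proof}
See Appendix A.
\end{proof}

Let $P$ be a small closed ball about $0$ on which $\mathcal G$ is a
diffeomorphism and $g_p>0$. We also require $\lambda_n(g_p)\ne\nu_j$ for all
$p\in P$, all $j$ and all $n\ne2j$. Fix $M>\max_{p,t}g_p(t)$. From now on
$g=g_p$, and all estimates are uniform for $p\in P$.

For $\nu=\nu_j$ we write $\lambda=\lambda_{2j}(g)$ and $U=U_{2j}(g)$. Let
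$\bar v(t)$ be the mean of $v$ over the vertical section of $G_\delta$ at
$x=x_0+\delta t$. A function $T\in H_0^1(0,1)$ is regarded as a function on
$G_\delta$ that is independent of $y$, and is extended by zero to $\Pi_\delta$.
Then $\|T\|\le C\delta^{1/2}\|T\|_{H^1}$. As a complement of the resonant mode
$U$ we take
\[
 \cV=\Big\{v:\ \int_0^1U\bar v\,dt=0\Big\}.
\]

\begin{lemma}\label{lem:gap}
For all sufficiently small $\delta$ the following hold.
\begin{itemize}
\item[(i)] For all $v$, we have
$|\bar v(0)|+|\bar v(1)|\le C\delta^{-1/8}\|v\|$ and
$\|v\|_{L^2(\partial D_\delta)}\le C\|v\|$.
\item[(ii)] For all $v$ and all $T\in H^1_0(0,1)$,
\[
 Q(T,v)=\delta x_0^\sigma\int_0^1(gT'\bar v'-\nu T\bar v)\,dt
 +\cO(\delta^{3/2})\|T\|_{H^1}\|v\| .
\]
\item[(iii)] The operator that $Q$ defines on $\cV$ is invertible, and its
inverse is bounded uniformly in $\delta$.
\end{itemize}
\end{lemma}
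\begin{proof}
See Appendix B.
\end{proof}

For $v\in\cV$, parts (i) and (ii) and an integration by parts give
\begin{equation}\label{eq:QU}
 Q(U,v)=\delta x_0^\sigma\big[gU'\bar v\big]_0^1+\cO(\delta^{3/2})\|v\|
 =\cO(\delta^{7/8})\|v\| .
\end{equation}
By (iii) there is a unique $w\in\cV$ such that $\phi=U+w$ satisfies
\begin{equation}\label{eq:w}
 Q(\phi,v)=0\ \text{ for all }v\in\cV,\qquad\text{and moreover}\qquad
 \|w\|=\cO(\delta^{7/8}).
\end{equation}
Note that $\phi\ne0$, because $\int_0^1U\bar\phi\,dt=1$. Define
\[
 \cA=Q(\phi,U),\qquad
 \cB=L^\sigma kJ'(kL)\,\phi_0-\cA\int_0^1U\bar\Psi\,dt .
\]
By \eqref{eq:choice}, this $\phi$ solves \eqref{eq:match} if and only if
\begin{equation}\label{eq:char}
 \cA=0,\qquad\cB=0 .
\end{equation}
These are the characteristic equations. The first is the resonance condition,
and the second says that the resonance does not radiate.

\begin{lemma}\label{lem:asym}
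As $\delta\to0$,
\[
 \cA=\delta x_0^\sigma(\lambda-\nu)+\cO(\delta^{7/4}),\qquad
 \cB=\delta x_0^\sigma\nu\Psi(x_0,0)\int_0^1U\,dt+\cO(\delta^{11/8}).
\]
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:gap}(ii),
$Q(U,U)=\delta x_0^\sigma(\lambda-\nu)+\cO(\delta^2)$. By \eqref{eq:QU} and
\eqref{eq:w}, $Q(U,w)=\cO(\delta^{7/4})$. This gives the first formula.

The function $\Psi-(\int_0^1U\bar\Psi\,dt)\,U$ belongs to $\cV$. So
\eqref{eq:w} yields
\begin{equation}\label{eq:test}
 Q(U,\Psi)+Q(w,\Psi)=\cA\int_0^1U\bar\Psi\,dt .
\end{equation}
We have $\bar\Psi=\Psi(x_0,0)+\cO(\delta)$ and $\bar\Psi'=\cO(\delta)$. Hence
Lemma~\ref{lem:gap}(ii) gives
\[
 Q(U,\Psi)=-\delta x_0^\sigma\nu\Psi(x_0,0)\int_0^1U\,dt+\cO(\delta^{3/2}).
\]
Next, $\Psi_n=0$ for $n\ge1$, and $w_0=\phi_0$. So Green's formula gives
\[
 Q(w,\Psi)=L^\sigma kJ'(kL)\,\phi_0
 +\int_{\partial D_\delta}w\,\partial_n\Psi\,x^\sigma d\ell .
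\]
The length of $\partial D_\delta$ is $\cO(\delta)$. By Lemma~\ref{lem:gap}(i),
the last integral is $\cO(\delta^{1/2}\|w\|)=\cO(\delta^{11/8})$. Substitution
in \eqref{eq:test} gives the second formula.
\end{proof}

\subsection{Trapped modes at prescribed frequencies}

We arrive at the second main result.

\begin{theorem}\label{thm:trap}
Let $H>0$ and $0<\nu_1<\dots<\nu_N$ be given.
\begin{itemize}
\item[(i)] In two-dimensional water of depth $H$, there are two submerged
bodies, mirror images of each other, that support a trapped mode at each
$\nu_j$.
\item[(ii)] In three-dimensional water of depth $H$, there is a submerged solid
ring of revolution that supports an axisymmetric trapped mode at each $\nu_j$.
\end{itemize}
\end{theorem}
\begin{proof}
Let $\cA_j$, $\cB_j$ and $\Psi_j$ correspond to $\nu=\nu_j$. By
\eqref{eq:choice} we may define
\[
 \mathcal G_\delta(p)=\frac1{\delta x_0^\sigma}
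 \Big(\cA_j,\ \frac{\cB_j}{\nu_j\Psi_j(x_0,0)}\Big)_{j=1}^N,\qquad p\in P .
\]
Near $t=0$ and $t=1$ the profile $g_p$ does not depend on $p$. So a vertical
stretching of the gap identifies the domains $\Pi_\delta$ for different $p$.
Under this identification $Q$, $U$ and the functional defining $\cV$ depend
continuously on $p$. Hence so does $w$, and $\mathcal G_\delta$ is continuous.

By Lemma~\ref{lem:asym}, $\mathcal G_\delta\to\mathcal G$ uniformly on $P$. The
Brouwer degree of $\mathcal G$ on $P$ at $0$ is $\pm1$. Therefore, for every
sufficiently small $\delta$, there is $p\in P$ with $\mathcal G_\delta(p)=0$.
For this one body $D_\delta$, equations \eqref{eq:char} hold at all $N$
frequencies. The cases $\sigma=0$ and $\sigma=1$ give (i) and (ii).
\end{proof}

\begin{remark}
The theorem does not exclude further trapping frequencies of the same
structure.
\end{remark}

\section{Discussion and conclusion}

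In two dimensions, the possibility of trapping is decided by the number of
bodies. With at most one body there is no trapping frequency, whatever the
shapes of the body and the bottom. With two bodies, the trapping frequencies can
include any given finite set.

The narrow gap also suggests the form of the multiplier \eqref{eq:m}. The
following reasoning is only a motivation and was not used in the proofs. Seen
from the surrounding fluid, the mouth of a resonant gap is a point source. A
shallow shelf at the waterline of a body can thus imitate a source there. An
identity that is valid for all shapes should therefore tolerate a double pole of
$\Phi'^2$ at $s=\pm1$, and this leads to the double zeros of $m$.

Several questions remain. The proof of Theorem~\ref{thm:unique} relies on
conformal invariance, so it does not apply to oblique waves or to three
dimensions. By Theorem~\ref{thm:trap}(ii), a three-dimensional analogue must
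restrict the body even if it is submerged. We do not know whether a body
homeomorphic to a ball can trap waves. It would also be of interest to find the
largest multiplicity of a trapping frequency for a given number of bodies.

\appendix

\section{Eigenvalues and eigenfunctions of the gap profile}

\noindent\textbf{Proof of Lemma~\ref{lem:string}.}
We use the following result from \cite[Chapter 6]{PT}. Every strictly increasing
real sequence of the form $n^2\pi^2+c+\epsilon_n$, with
$(\epsilon_n)\in\ell^2$, is the Dirichlet spectrum of $-d^2/d\xi^2+V$ on $(0,1)$
for some real $V\in L^2$ that is even about $1/2$.

Choose such a sequence with $\lambda_1>0$ and $\lambda_{2j}=\nu_j$ for $j\le N$.
Let $\vartheta$ be the even solution of $\vartheta''=V\vartheta$ with
$\vartheta(1/2)>0$ and $\int_0^1\vartheta^2=1$. Since $\lambda_1>0$, it is
positive on $[0,1]$. Put $t=\int_0^\xi\vartheta^2$ and
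$g_*(t)=\vartheta(\xi)^4$. Division of the eigenfunctions by $\vartheta$
transforms the problem into \eqref{eq:string} with $g=g_*$. The function $g_*$
is $C^1$ and even about $1/2$. So $U_{2j}$ is odd, and $\mathcal G(0)=0$.

The eigenvalues are simple, so $\mathcal G$ is smooth near $0$. We compute its
derivative at $g=g_*$ in a direction $\chi$, and denote derivatives by a dot.
Fix $j$, and write $U=U_{2j}$ and $\lambda=\nu_j$. Then
$\dot\lambda=\int\chi U'^2$, and
\[
 \int_0^1(g\dot U'T'-\lambda\dot UT)\,dt
 =\dot\lambda\int_0^1UT\,dt-\int_0^1\chi U'T'\,dt,\qquad T\in H_0^1(0,1).
\]
Let $R_j$ be the even solution of $-(gR')'=\lambda R$ with $R_j(0)=R_j(1)=1$. It
exists because a nonzero even solution cannot be a Dirichlet eigenfunction for
$\lambda$. Take $T=R_j-1$. Then $\int UT=0$ by parity, and we obtain
\[
 \lambda\int_0^1\dot U\,dt=-\int_0^1\chi\,U'R_j'\,dt .
\]
Put $P_j=gU_{2j}'$ and $S_j=gR_j'$. It remains to show that the $2N$ continuous
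functions $P_j^2$ and $P_jS_j$ are linearly independent. Once this is known, the
$\chi_i$ can be chosen so that the Jacobian of $\mathcal G$ at $0$ is
invertible.

We use the classical orthogonality argument for products of solutions
(cf.\ \cite[Chapter 2]{PT}). Both $P_j$ and $S_j$ solve $-v''=\nu_jv/g$, and
$P_j'=-\nu_jU_{2j}$ vanishes at $0$ and $1$. Let $\{v,w\}=vw'-v'w$ and
$\omega(v,w)=\int_0^1\{v,w\}\,g^{-1}dt$. Let $v$ be $P_i$ or $S_i$, and let $w$
be $P_j$ or $S_j$. Then
\[
 \{P_iv,P_jw\}=vw\,\{P_i,P_j\}+P_iP_j\,\{v,w\},\qquad
 \{v,w\}'=(\nu_i-\nu_j)\,vw/g .
\]
Consequently
\[
 (\nu_i-\nu_j)\,\omega(P_iv,P_jw)=\Big[\{P_i,P_j\}\,\{v,w\}\Big]_0^1=0 .
\]
On the other hand, $\{P_j,S_j\}=-\nu_jg(0)U_{2j}'(0)$ is a nonzero constant, so
\[
 \omega(P_j^2,P_jS_j)=\{P_j,S_j\}\int_0^1P_j^2\,g^{-1}dt\ne0 .
\]
The matrix of $\omega$ on the $2N$ functions is thus block diagonal with
invertible blocks. Hence the functions are independent. \qed

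\section{Estimates in the narrow gap}

\noindent\textbf{Proof of Lemma~\ref{lem:gap}.}
Let $O_\delta=\Pi\setminus\big([x_0,x_0+\delta]\times[-M\delta^2,0]\big)$ be the
region outside the body and the gap. There are bi-Lipschitz maps of $O_\delta$
onto $\Pi$, with constants independent of $\delta$, that equal the identity
outside a $C\delta$-neighborhood of $(x_0,0)$. To construct them, turn each of
the two vertical steps into a ramp by a fixed map rescaled by $\delta^2$, and
then flatten the boundary by a vertical stretching.

By Poincar\'e's inequality, the transplant $v^\sharp$ of $v|_{O_\delta}$ has
norm at most $C\|v\|$ in $H^1(\Pi;x^\sigma dx\,dy)$. The planar trace theorem
then bounds $v$ by $C\|v\|$ in $L^{16}$ of the part of $\partial O_\delta$ near
$(x_0,0)$. The two mouths of the gap lie in this part, and their lengths are
comparable to $\delta^2$. H\"older's inequality gives the first bound in (i). It
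also gives the second bound on the base and the sides of $D_\delta$.

In the gap put $\tilde v(t,\eta)=v(x_0+\delta t,\delta^2g(t)\eta)$ for
$(t,\eta)\in\Sigma=(0,1)\times(-1,0)$. Then
\[
 dx\,dy=\delta^3g\,dt\,d\eta,\qquad
 \partial_yv=\frac{\partial_\eta\tilde v}{\delta^2g},\qquad
 \partial_xv=\frac1\delta\Big(\partial_t\tilde v-\frac{g'}{g}\,\eta\,
 \partial_\eta\tilde v\Big),\qquad
 \bar v=\int_{-1}^0\tilde v\,d\eta .
\]
It follows that
\begin{equation}\label{eq:B1}
 \|\partial_\eta\tilde v\|_{L^2(\Sigma)}\le C\delta^{1/2}\|v\|,\qquad
 \|\partial_t\tilde v\|_{L^2(\Sigma)}+\|\tilde v(\cdot,0)\|_{L^2(0,1)}
 \le C\delta^{-1/2}\|v\| .
\end{equation}
Hence
\begin{equation}\label{eq:B2}
 \sup_\eta\|\tilde v(\cdot,\eta)-\bar v\|_{L^2(0,1)}\le C\delta^{1/2}\|v\|,
 \qquad \|\bar v\|_{H^1(0,1)}\le C\delta^{-1/2}\|v\| .
\end{equation}
The first of these bounds says that the higher vertical modes are small. Taking
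$\eta=-1$ bounds the trace on the top of $D_\delta$, and this completes (i).

For (ii), we have exactly
\[
 Q(T,v)=\delta\int_\Sigma T'\big(g\,\partial_t\tilde v
 -g'\eta\,\partial_\eta\tilde v\big)x^\sigma dt\,d\eta
 -\nu\delta\int_0^1T\,\tilde v(t,0)\,x^\sigma dt .
\]
Since $x^\sigma=x_0^\sigma+\cO(\delta)$ in the gap, (ii) follows from
\eqref{eq:B1} and \eqref{eq:B2}.

The operator in (iii) is self-adjoint, so it suffices to bound it from below.
Suppose that this fails. Then there are sequences $\delta\to0$, $p\to p_*\in P$
and $v\in\cV$ such that $\|v\|=1$ and the norm of $Q(v,\cdot)$ on $\cV$ tends to
zero. After passing to a subsequence, $v^\sharp$ converges weakly to some $v_*$
in $H^1(\Pi;x^\sigma dx\,dy)$, and $\delta^{1/2}\bar v$ converges weakly to some
$V_*$ in $H^1(0,1)$.

A function on $\Pi$ that vanishes near $(x_0,0)$ belongs to $\cV$ for small
$\delta$. Such functions are dense, because a point has zero capacity in the
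plane. Hence $v_*$ lies in the kernel of the form $Q$ for the rectangle without
a body. Expand $v_*$ in the basis $\{Y_n\}$. The coefficient of $Y_0$ is a
multiple of $J(kx)$ whose derivative vanishes at $L$, so it is zero by
\eqref{eq:choice}. For $n\ge1$ the coefficient $c_n(x)$ satisfies
\[
 \int_0^L(c_n'^2+\kappa_n^2c_n^2)\,x^\sigma dx+L^\sigma d_nc_n(L)^2=0 .
\]
Thus $v_*=0$. By compactness of the trace, $v\to0$ in $L^2$ on the free surface
outside the gap.

By (i), $V_*\in H_0^1(0,1)$. Moreover, $V_*$ is orthogonal to
$U_*=U_{2j}(g_{p_*})$. Let $T\in H_0^1(0,1)$ be orthogonal to $U_*$. We test with
$\delta^{-1/2}\big(T-(\int_0^1TU\,dt)\,U\big)$, which belongs to $\cV$ and has
bounded norm. By (ii), in the limit,
\[
 \int_0^1(g_{p_*}V_*'T'-\nu V_*T)\,dt=0 .
\]
Since $\lambda_n(g_{p_*})\ne\nu$ for $n\ne2j$, this forces $V_*=0$. Therefore
$\delta^{1/2}\bar v\to0$ in $L^2(0,1)$. By \eqref{eq:B2}, $v\to0$ in $L^2$ on the
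free surface of the gap as well. Finally,
\[
 Q(v,v)\ge\|v\|^2-(1+\nu)\int_0^Lv(x,0)^2x^\sigma dx\to1,
\]
which contradicts the choice of $v$. \qed

\end{document}
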